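# Low-dimensional projective unitary representations of mapping class groups and the Fibonacci representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2011, L. Funar estimated the largest $N$ such that every projective unitary representation of degree $N$ of the mapping class group of genus $g$ has finite image. His lower bound has order $\sqrt g$. His upper bound is exponential and comes from the Fibonacci representation. We prove that the upper bound is the exact value for every $g\ge17$. More generally, for $g\ge4$ we classify the irreducible projective unitary representations of dimension less than $13\cdot4^{g-4}$, a range which is optimal for our list up to a constant factor. We also classify, in every dimension, those in which a Dehn twist has two eigenvalues. The proofs use the small representations of the braid group on 3 strands and the central characters of Hecke algebras.

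**Keywords:** Mapping class groups, Hecke algebras, Braid groups, Quantum representations, Weil representations.

## Introduction

The *mapping class group* $\mathrm{Mod}(S_g)$ is the group of isotopy classes of orientation-preserving homeomorphisms of the closed surface of genus $g$. Topological quantum field theory provides homomorphisms $\mathrm{Mod}(S_g)\to PU(N)$ with infinite image. One of them is the *Fibonacci representation*, of dimension
$$F_g=\Big(\tfrac{5+\sqrt5}{2}\Big)^{g-1}+\Big(\tfrac{5-\sqrt5}{2}\Big)^{g-1}.$$
M. Freedman, M. Larsen and Z. Wang proved that its image is dense [7].

Let $N_g$ be the largest $N$ such that every homomorphism $\mathrm{Mod}(S_g)\to PU(N)$ has finite image. The problem of estimating this number was studied by L. Funar [8], who obtained a lower bound of order $\sqrt g$ and the upper bound $N_g<F_g$.

Later work concerns linear representations, not necessarily unitary. J. Franks and M. Handel [6] and M. Korkmaz [16] showed that those of dimension less than $2g$ are trivial. J. Kaufmann, N. Salter, Z. Zhang and X. Zhong classified them up to dimension $3g-3$ [15], and T. Brevidelli studied their kernels up to dimension $g(g-1)$ [2]. All these ranges are polynomial in $g$. We prove that
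$$N_g=F_g-1\qquad\text{for every } g\ge17,$$
and that the Fibonacci representation and its complex conjugate are the only examples of dimension $F_g$.

The method comes from E. Chavli's thesis [3, §2.3], which recovers the classification by I. Tuba and H. Wenzl [23] of the small representations of the braid group $B_3$. There, a bound on the dimension forces a polynomial relation on the generators, so one is dealing with a module over a Hecke algebra of finite rank. Its simple modules are obtained by specializing the generic ones, and they are separated by the scalar through which the centre of the braid group acts. We apply this to the braid groups that map to the mapping class group. The new point is that the central element of $B_4$ becomes a product of two Dehn twists, each of which satisfies the same polynomial relation as the generators. This leaves only finitely many parameters.

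In Section 1 we fix the notation and describe the examples. In Section 2 we classify the representations in which a twist has two eigenvalues. In Section 3 we show that a third eigenvalue forces the dimension to grow like $4^g$. There we regard the eigenspaces of a twist as modules for a subsurface, as in [6] and [16]. Section 4 contains the classification and its consequences.

Our results leave open the exact value of $N_g$ for $g\le16$. For linear unitary representations with infinite image we obtain a lower bound on the dimension, but not the minimum.

## 1. Projective unitary representations

This section contains the preliminaries and the list of representations that appear in the classification.

### 1.1 Some preliminaries

Throughout, $g\ge4$ and $S$ is a compact oriented surface of genus $g$ with one boundary component. Since $\mathrm{Mod}(S)$ surjects onto $\mathrm{Mod}(S_g)$, it is enough to study $S$. Subsurfaces are compact and connected, and $T_c$ is the Dehn twist along a simple closed curve $c$.

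Two curves are *dual* if they cross exactly once. A regular neighbourhood of two dual curves is a *handle*. A family of disjoint curves, or a subsurface, is *nonseparating* if its complement is connected.

Let $\Sigma\subset S$ be a subsurface of genus $h\ge2$. Choose a chain $c_1,\dots,c_{2h}$ in $\Sigma$, so that consecutive curves are dual and the others are disjoint. Let $z,z'$ be the boundary curves of a neighbourhood of $c_1\cup c_2\cup c_3$. Both are dual to $c_4$ and disjoint from the other $c_i$, and $c_1,c_3,z$ bound a nonseparating pair of pants. We use the following standard facts (see [4], and [17, Proposition 2.10] for the first).

- $\mathrm{Mod}(\Sigma)$ is generated by the boundary twists and the twists along the following curves: the $c_i$, the curve $z$, and some curves dual to $c_{2h}$ and disjoint from the other $c_i$. We call these curves *the generators*.
- $\mathrm{Mod}(\Sigma)$ is perfect if $h\ge3$.
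- The *chain relation* $(T_{c_1}T_{c_2}T_{c_3})^4=T_zT_{z'}$ holds.
- The *lantern relation* holds: in a four-holed sphere, the product of the four boundary twists equals the product, in a suitable order, of the twists along three interior curves that meet pairwise twice.

We fix a homomorphism $\rho:\mathrm{Mod}(S)\to PU(V)$, with $V$ finite-dimensional. The next lemma is a form of the description of the central extensions of $\mathrm{Mod}(S)$ in [9].

**Lemma 1.1.** *There are unitary lifts $t_c$ of $\rho(T_c)$, for $c$ nonseparating, such that:*

*(i) $At_cA^{-1}=t_{\varphi(c)}$ whenever $A$ lifts $\rho(\varphi)$.*

*(ii) The lantern relations of all nonseparating four-holed spheres hold for the $t_c$.*

*Proof.* Choose a lift $t$ of one $\rho(T_a)$. Taking commutators with $t$ defines a character of the stabilizer of $a$. This stabilizer is generated by the image of the perfect group $\mathrm{Mod}(S\setminus a)$ and by $(T_aT_b)^3$, where $b$ is dual to $a$. After rescaling, a lift $t'$ of $\rho(T_b)$ satisfies $tt't=t'tt'$, and then $(tt')^3$ commutes with $t$. Hence the character is trivial, and (i) defines $t_c$ for every $c$.

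The lanterns in (ii) form one orbit under $\mathrm{Mod}(S)$, so they hold up to a common scalar. Their two sides have three and four factors. We can therefore remove this scalar by rescaling all the $t_c$. ∎

By (i), the $t_c$ satisfy the commutation and braid relations. We write $t_i=t_{c_i}$. There is a scalar $\zeta$ such that
$$(t_1t_2t_3)^4=\zeta\,t_zt_{z'}.\tag{1}$$

**Definition 1.2.** Let $\Gamma(\Sigma)$ be the group generated by the $t_c$ with $c$ nonseparating in $\Sigma$. A *$\Sigma$-module* is a $\Gamma(\Sigma)$-invariant subspace of $V$. Its *eigenvalues* are those of any one of these $t_c$.

**Remark 1.3.**

(i) Configurations of curves that are equivalent under $\mathrm{Mod}(\Sigma)$ give operators that are conjugate under $\Gamma(\Sigma)$. The group $\Gamma(\Sigma)$ is generated by the $t_c$ with $c$ a generator.

(ii) Suppose that $t_1$ and $t_2$ commute on an irreducible $\Sigma$-module. They are then equal, by the braid relation, so all the $t_c$ act by one scalar. The same holds if $t_1=t_3$, since then $t_3$ and $t_4$ commute.

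(iii) We call a boundary component $c$ of $\Sigma$ *admissible* if it is nonseparating in $S$. Such a $c$ is a boundary component of a nonseparating four-holed sphere in $\Sigma$, whose six other lantern curves are nonseparating in $\Sigma$. Hence $t_c$ is a central element of $\Gamma(\Sigma)$, and it acts by a scalar on each irreducible $\Sigma$-module. If the module has only one eigenvalue, this scalar is $1$. If moreover $h\ge3$, a lantern in the interior of $\Sigma$ shows that the eigenvalue is $1$.

### 1.2 The examples

**The semion representation.** The $SU(2)$ theory at level one [1] gives a projective unitary representation $\mathcal C$ of $\mathrm{Mod}(S_g)$ of dimension $2^g$. A twist has two eigenvalues, with ratio $\pm i$.

**The Fibonacci representations.** The $SO(3)$ theory at a fifth root of unity [1, 7] has a trivial and a nontrivial colour. Giving these colours to $\partial S$, we obtain projective unitary representations $\mathcal F$ and $\mathcal F'$ of $\mathrm{Mod}(S)$, of dimensions $F_g$ and $F_{g+1}-2F_g$.

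A basis is indexed by the colourings of a pants decomposition in which no pair of pants has exactly one nontrivial boundary colour. The twist along a pants curve acts by $1$ or $e^{4\pi i/5}$ according to its colour, and a curve of trivial colour may be cut and capped off. In genus one, $\mathcal F$ is an irreducible $B_3$-module of dimension 2 and $\mathcal F'$ is the character $e^{4\pi i/5}$. The representation $\mathcal F$ factors through $\mathrm{Mod}(S_g)$ and has dense image [7].

**The Weil representations.** Let $\omega=e^{2\pi i/3}$. Let $\tilde H$ be the first homology, modulo 3, of the unit tangent bundle of $S$, and let $\phi\in\tilde H$ be the class of the fibre. The intersection form pulls back to $\tilde H$, with radical $\langle\phi\rangle$. For $j\in\{0,1\}$, consider the algebra generated by unitaries $u_x$, $x\in\tilde H$, with
$$u_xu_y=\omega^{\langle x,y\rangle}u_{x+y},\qquad u_\phi=\omega^j.$$
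It is a matrix algebra of degree $3^g$, on which $\mathrm{Mod}(S)$ acts through a finite group of $*$-automorphisms. This gives a projective unitary representation with finite image.

For $j=0$ it is the Weil representation of $Sp_{2g}(\mathbb F_3)$, which is the sum of two irreducible representations $\mathcal W^\pm$ of dimensions $(3^g\pm1)/2$. For $j=1$ we denote it by $\mathcal W'$.

The twist $T_c$ acts on $\tilde H$ as the transvection along the tangent lift $\tilde c$, and the tangent lifts of the oriented boundary of a subsurface $Y$ add up to $\pm\chi(Y)\phi$ (see [22]). The transvection is implemented by the operator that equals $\omega^{\pm k^2}$ on the $\omega^k$-eigenspace of $u_{\tilde c}$. Hence a twist has two eigenvalues, with ratio $\omega^{\pm1}$, and one of its eigenspaces is the fixed space of $u_{\tilde c}$.

## 2. The representations with two eigenvalues

In this section we show that a quadratic relation on the twists is possible for only finitely many parameters. We then treat these parameters case by case.

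Until §2.5, $\Sigma$ has genus $h\ge3$ and $W$ is an irreducible $\Sigma$-module with exactly two eigenvalues $\lambda,\mu$. We assume that $r:=\mu/\lambda\ne-1$, and we set
$$D=|\lambda-\mu|^2=2-r-r^{-1},\qquad \tau=1/D.$$
Let $e_c$ be the orthogonal projection of $W$ onto the $\mu$-eigenspace of $t_c$. We write $e_i=e_{c_i}$ and $Q=e_z+e_{z'}$.

### 2.1 The quadratic Hecke algebra

A chain of $n-1$ curves makes $W$ a module over the Hecke algebra $H_n$, the quotient of $\mathbb CB_n$ by the relations $(s_i-\lambda)(s_i-\mu)=0$. This module is semisimple, because it is unitary. We label Specht modules by partitions, so that $s_i$ acts on $(n)$ by $\lambda$. Let $\ell\in\{3,4,\dots,\infty\}$ be the order of $-r$. We recall the following from [19].

- Every simple module is a composition factor of a Specht module.
- The restriction of a Specht module to $H_{n-1}$ is filtered according to the usual branching rule.
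- If $\ell>n$, then $H_n$ is semisimple, and restrictions to parabolic subalgebras decompose as for the symmetric group.
- A Specht module with no hook length divisible by $\ell$ is simple.

The simple $H_3$-modules are the characters $\chi_\lambda,\chi_\mu$ and, when $\lambda^2-\lambda\mu+\mu^2\ne0$, one module $X$ of dimension 2 (see [3, §2.3]). On $X$ we have $e_1e_2e_1=\tau e_1$. By Remark 1.3(ii), $X$ occurs in $W$. Therefore $D>1$, and $r$ does not have order 6. Let $f$ and $p$ be the projections of $W$ onto the isotypic components of $\chi_\lambda$ and $\chi_\mu$ for $t_1,t_2$.

The central element $(t_1t_2t_3)^4$ acts on the Specht module $\sigma$ of $H_4$ by $\lambda^{12}r^{k_\sigma}$, where $k_\sigma$ is given below.

| $\sigma$ | $(4)$ | $(31)$ | $(22)$ | $(211)$ | $(1^4)$ |
|---|---|---|---|---|---|
| $k_\sigma$ | 0 | 4 | 6 | 8 | 12 |
| restriction to $H_3$ | $\chi_\lambda$ | $\chi_\lambda+X$ | $X$ | $X+\chi_\mu$ | $\chi_\mu$ |

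We have $e_1=e_3$ on $(4)$, $(22)$ and $(1^4)$, and $e_1e_3=0$ on $(31)$. These five modules are simple unless $D=2$, that is, $r=\pm i$. In that case the simple modules are $(4)$, $(22)$, $(1^4)$ and a common factor of $(31)$ and $(211)$ which restricts to $X$. We keep the name $(31)$ for this factor.

A *sector* is a simple $H_4$-module that occurs in $W$, or its isotypic component.

**Lemma 2.1.**

*(i) $Q$ acts on each sector $\sigma$ by a scalar $n_\sigma\in\{0,1,2\}$, and $r^{k_\sigma-n_\sigma}$ does not depend on the sector.*

*(ii) Suppose that all nonseparating twists of a genus 2 subsurface of $\Sigma$ act by $\lambda$ on some nonzero vector. Then $(4)$ is a sector and $n_4=0$.*

*(iii) If $f\ne0$, then $D\neq2$ and $(31)$ is a sector. If $p\ne0$, then $D\neq 2$ and $(211)$ is a sector.*

*(iv) Let $x\in\{f,p\}$. Then $\operatorname{tr}(xQ)=2\operatorname{tr}(xe_4)$. If this number is zero and $x\neq0$, then $(4)$ is a sector and $n_4=0$.*

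*Proof.* (i) On the $n$-eigenspace of $Q$ we have $t_zt_{z'}=\lambda^2r^n$. The numbers $1,r,r^2$ are distinct, so the claim follows from (1).

(ii) By a change of coordinates, we may assume that the subsurface contains $c_1,\dots,c_4,z,z'$.

(iii) Otherwise $fW$ is the sector $(4)$. Then $t_1,t_2,t_3$ act on $fW$ by $\lambda$, and the twists along the other generators commute with $f$. Hence $fW$ is invariant, so $fW=W$, which is absurd. The argument for $p$ is the same.

(iv) Let $E$ be the handle of $c_1,c_2$. The projections $xe_c$, for $c$ nonseparating in $\Sigma\setminus E$, are conjugate to each other. The curves $z,z',c_4$ are of this kind, which gives the equality. If the trace is zero, all these projections vanish and (ii) applies. ∎

**Proposition 2.2.** *We have $f=0$ or $p=0$.*

*Proof.* Suppose that both are nonzero. Then $(31)$ and $(211)$ are sectors, and $r^{4+n_{31}-n_{211}}=1$. The exponent lies between 2 and 6, and $r$ does not have order 1, 2, 4 or 6. So $r$ has order 3 or 5. Exchanging $\lambda$ and $\mu$ transposes the partitions and replaces $n$ by $2-n$. Up to this exchange, there are the three cases below.

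When $r$ has order 3 we have $\ell=6$, so $H_5$ is semisimple. Let $M_\sigma$ be the multiplicity of $\sigma$ in $W$, regarded as an $H_5$-module. Pieri's rule gives
$$\operatorname{tr}(fe_4)=M_{41}+M_{311},\qquad \operatorname{tr}(pe_4)=M_{221}+M_{2111}+M_{1^5}.$$

**C1.** *$r$ has order 5 and $(n_{31},n_{211})=(1,0)$.* By Lemma 2.1(i), $(1^4)$ is not a sector, and $n_4=2$ if $(4)$ is one. Hence $pQ=0$, which contradicts Lemma 2.1(iv).

**C2.** *$r$ has order 3 and $(n_{31},n_{211})=(2,0)$.* Then $n_\sigma=1$ on the other sectors. Lemma 2.1(iv) gives
$$M_{2111}+M_{1^5}=2(M_{221}+M_{2111}+M_{1^5}).$$
Both sides must vanish. The same lemma then gives $n_4=0$, a contradiction.

**C3.** *$r$ has order 3 and $(n_{31},n_{211})=(0,1)$.* Then $n_\sigma=2$ on the other sectors, and Lemma 2.1(iv) gives
$$M_5+M_{41}=M_{41}+M_{311}.$$
On a copy of $(5)$ we would have $t_4=\lambda$ and $t_z=\mu$, which violates the braid relation. Hence $M_{311}=M_5=0$.

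Let $W_+$ be the sum of the components $(41)$ and $(32)$. Let $W_-$ be the sum of the components $(221)$, $(2111)$ and $(1^5)$. Then $W=W_+\oplus W_-$, and both summands are nonzero because $f,p\neq0$.

Extend $c_1,\dots,c_4$ by $c_5$ or by $z$, to obtain an action of $H_6$. The only partition of 6 that contains a partition from each of the two lists is $(321)$. Its hook lengths are less than 6, so this Specht module is simple. It contains $(311)$, so it does not occur in $W$. Therefore $t_5$ and $t_z$ preserve $W_+$. The twists along the remaining generators lie in $H_5$ or commute with it. Thus $W_+$ is invariant, a contradiction. ∎

### 2.2 The four types

From now on we label the eigenvalues so that $p=0$. We then have the Temperley–Lieb relation
$$e_ae_be_a=\tau e_a\qquad\text{for all dual curves }a,b.\tag{2}$$
Let $f_m$ be the projection onto $\bigcap_{i<m}\ker e_i$, so that $f_3=f$. Set $\kappa_1=1$ and $\kappa_{m+1}=1-\tau/\kappa_m$. As long as $\kappa_1,\dots,\kappa_{m-1}$ are nonzero, the recursion of V. Jones and H. Wenzl [13, 24] gives
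$$e_mf_me_m=\kappa_mf_{m-1}e_m.\tag{3}$$
In particular, $\kappa_3=\frac{D-2}{D-1}$ and, for $D\neq2$, $\kappa_4=\frac{D^2-3D+1}{D(D-2)}$.

**Proposition 2.3.** *We have $e_1e_3\ne0$. After exchanging $\lambda$ and $\mu$ if necessary when $D=2$, the module $W$ has one of the following types.*

| Type | $D$ | $r$ | $n_{22}$ | $n_{31}$ | $n_4$ |
|---|---|---|---|---|---|
| I | $2$ | $\pm i$ | 2 | 0 | no such sector |
| II | $3$ | $\omega^{\pm1}$ | 2 | 0 | 2 |
| III | $3$ | $\omega^{\pm1}$ | 0 | 1 | 0 |
| IV | $(5+\sqrt5)/2$ | $e^{\pm4\pi i/5}$ | 2 | 0 | 1 |

*Proof.* The possible sectors are $(4)$, $(31)$ and $(22)$. The sector $(31)$ occurs, since $t_1\ne t_3$.

Suppose that $e_1e_3=0$. Then $(22)$ is not a sector, and $e_1e_c=0$ for every nonseparating curve $c$ of $\Sigma\setminus c_1$. This gives $n_{31}=0$ and, by Lemma 2.1(ii), $n_4=0$. So $Q=0$, which is absurd. Hence $e_1e_3\neq0$ and $(22)$ is a sector. By conjugation, $e_1e_4\ne0$.

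Looking at each sector, we find $e_1Q=n_{22}e_1e_3+n_{31}e_1(1-e_3)$. We multiply on both sides by $e_4$. Since $e_4Qe_4=2\tau e_4$ by (2), we obtain
$$n_{22}+(D-1)n_{31}=2.$$
Lemma 2.1(i) also gives $r^{2-n_{22}+n_{31}}=1$. So $(n_{22},n_{31})$ is $(2,0)$, or $(0,1)$ with $D=3$, or $(0,2)$ with $D=2$.

If $D=2$, then $f=p=0$ by Lemma 2.1(iii). We may therefore exchange $\lambda$ and $\mu$, and we get type I.

Let $D\neq2$. The operator $e_3fe_3=\kappa_3(1-e_1)e_3$ is positive and $(1-e_1)e_3\neq0$, so $D>2$. We have $f\ne0$, because $(31)$ is a sector. We also have $fe_4\ne0$. Indeed, Lemma 2.1(iv) would otherwise give $n_{31}=n_4=0$, and so $r^4=1$.

Now $fQ=n_4f_4+n_{31}(f-f_4)$, where we set $n_4=0$ if $(4)$ is not a sector. We multiply on both sides by $e_4$ and use (3). This gives $2\tau=n_4\kappa_4+n_{31}(1-\kappa_4)$, that is,
$$2(D-2)=n_4(D^2-3D+1)+n_{31}(D-1).$$
If $n_{31}=1$, then $D=3$ and $n_4=0$. If $n_{31}=0$, the solutions with $D>2$ are $n_4=2$ with $D=3$, and $n_4=1$ with $D=(5+\sqrt5)/2$. ∎

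When $\Sigma=S$, the projective representation on $W$ is determined by $r$ and the projections $e_1,\dots,e_{2g},e_z$. It remains to count the possibilities for these projections.

### 2.3 The cases of types I, II and IV

**Proposition 2.4.** *Let $\Sigma=S$ and fix $r$.*

*(i) There is at most one irreducible representation of type I. It has dimension $2^g$ and finite image.*

*(ii) There are at most two irreducible representations of type II, and at most two of type IV.*

*Proof.* (i) Set $P_c=1-2e_c$. Here $X$ is the only $H_3$-constituent and $\tau=1/2$, so $P_a$ and $P_b$ anticommute when $a,b$ are dual. Hence $P_1,\dots,P_{2g}$ generate a Clifford algebra, isomorphic to $M_{2^g}(\mathbb C)$. The values of $n_\sigma$ give $P_z=-P_1P_3$. This proves uniqueness and gives the dimension.

Each $t_c$ is proportional to $1\pm iP_c$. So the twists along the generators normalize the finite irreducible group generated by $i$ and the $P_j$. Hence the projective image is finite.

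(ii) Take the direct sum of finitely many irreducible representations of the same type. Let $A_m$ be the unital algebra of operators on this sum generated by $e_1,\dots,e_{m-1}$, together with $e_z,e_{z'}$ when $m\ge4$. We claim that, for $4\le m\le 2g$,
$$e_mA_me_m\subset A_{m-1}e_m\qquad\text{and}\qquad A_{m+1}=A_m+A_me_mA_m.\tag{4}$$
The first statement implies the second. The second implies the first for $m+1$, by (2) and because $e_{m+1}$ commutes with $A_m$. It is therefore enough to prove the first statement for $m=4$.

The projections $e_1,e_2,e_3$ generate the algebra $A_3+A_3e_3A_3$. It contains $Q$, which is a scalar on each sector. Set $R=e_z-e_{z'}$. In type II we have $R=0$. In type IV, $R$ is supported on the sector $(4)$ and $R^2=f_4$. In both cases
$$A_4=A_3+A_3e_3A_3+\mathbb CR.$$
By (2) we have $e_4Re_4=0$, and the claim follows.

Set $\varepsilon=e_4e_6\cdots e_{2g}$. By (4), $\varepsilon A_{2g+1}\varepsilon=A_3\varepsilon$.

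Let $j\ge2$. If $e_{2j}$ vanishes on an $A_{2j+1}$-module, then by (2) so do $e_1,e_2,e_3$ and $Q$. Since $n_4\ne0$, the module is zero. Applying this successively for $j=g,\dots,2$, we see that $\varepsilon$ kills no nonzero $A_{2g+1}$-module.

Hence $U\mapsto\varepsilon U$ is a bijection from the simple $A_{2g+1}$-modules to the simple $A_3\varepsilon$-modules. The latter are among $X$ and $\chi_\lambda$. ∎

The induction in (4) is that of the Jones tower [13]. In type IV, the element $R$ plays the role of the extra generator of the $D_6$ planar algebra [20].

### 2.4 The case of type III

The tensor model below is of the same kind as the metaplectic braid representations of [10].

**Proposition 2.5.** *Let $W$ be of type III.*

*(i) We have $f_5=0$ and $e_1e_3e_5\ne0$.*

*(ii) If $\Sigma=S$, then $W$ has dimension $3^g$ and is determined by $r$.*

*Proof.* Here $\tau=1/3$, so $\kappa_2,\dots,\kappa_5$ are $\frac23,\frac12,\frac13,0$. By (3), $e_5f_5e_5=0$, and so $e_5f_5=0$. We also have $e_zf_5=0$, since $n_4=0$. Thus $f_5W$ is a proper invariant subspace, and $f_5=0$.

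The projections $\Pi_0=1-Q$, $\Pi_1=e_z$, $\Pi_2=e_{z'}$ are mutually orthogonal. They satisfy
$$e_4\Pi_je_4=\tfrac13e_4,\qquad e_1\Pi_0=e_3\Pi_0.$$

We show that $e_4$ is injective on each $\Pi_jW$. For $j=1,2$ this follows from (2). The kernel of $e_4$ on $\Pi_0W$ is invariant under $t_1$ and $t_2$. On it we have $e_3=e_1$, so $\tau e_1=e_3e_4e_3=0$ there. The kernel therefore lies in $f_5W=0$.

Consequently the maps $\sqrt3\,\Pi_j:e_4W\to\Pi_jW$ are unitary isomorphisms. We may write $W=\mathbb C^3\otimes W'$, where the $\Pi_j$ are the coordinate projections of $\mathbb C^3$ and $e_4$ is the projection $J$ onto the line spanned by $(1,1,1)$.

The operators $e_1,e_2,e_6,\dots,e_{2h}$ commute with $e_4$ and the $\Pi_j$, so they act on $W'$. The projections $e_3$ and $e_5$ commute with the $\Pi_j$, so
$$e_3=\sum_j\Pi_j\otimes m_j,\qquad e_5=\sum_j\Pi_j\otimes m'_j$$
for some projections $m_j,m_j'$ of $W'$. Relation (2) gives $\sum m_j=\sum m_j'=1$, and we have $m_0=e_1$. Relation (2) also gives $e_2m_je_2=\frac13e_2$ and $m_je_2m_j=\frac13m_j$. Hence the $m_j$ and $e_2$ split off a second factor $\mathbb C^3$ in the same way.

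Each $m'_j$ commutes with $e_2$, with $m_0$ and with $m_j$. So $m'_1$ and $m_2'$ commute with all three $m_i$, and then so does $m'_0$. The $m'_j$ and $e_6,\dots,e_{2h}$ therefore act on the remaining factor. We repeat the construction with the $m_j'$ and $e_6$, and continue along the chain.

We arrive at $W=(\mathbb C^3)^{\otimes h}\otimes M$, where $e_{2k}$ acts as $J$ on the $k$-th factor. In the standard basis, indexed by $(j_1,\dots,j_h)$, the projections $e_1$, $e_z$ and $e_{2k+1}$ are given by the conditions $j_1=0$, $j_2=1$ and $j_k=j_{k+1}$. In particular $e_1e_3e_5\ne0$. If $\Sigma=S$, irreducibility forces $M=\mathbb C$. ∎

### 2.5 The classification

**Theorem 2.6.** *Let $g\ge4$. Let $\rho$ be an irreducible projective unitary representation of $\mathrm{Mod}(S)$ in which a nonseparating twist has at most two eigenvalues. Then either $\rho$ factors through $Sp_{2g}(\mathbb F_2)$, or it is, up to complex conjugation, one of*
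$$\mathcal C,\quad\mathcal W^+,\quad\mathcal W^-,\quad\mathcal W',\quad\mathcal F,\quad\mathcal F'.$$
*These six representations are irreducible.*

*Proof.* Suppose first that there is one eigenvalue, or that $r=-1$. Then $\rho$ kills the squares of all nonseparating twists. The left side of the chain relation is a pure braid, so $\rho$ also kills $T_zT_{z'}^{-1}$. This element normally generates the Torelli group [12], so $\rho$ factors through $\mathrm{Mod}(S_g)$. By [11], it then factors through $Sp_{2g}(\mathbb F_2)$.

Otherwise $\rho$ has one of the four types. Complex conjugation inverts $r$, so it suffices to realize the bounds of Propositions 2.4 and 2.5 for one value of $r$ in each type.

- The constituents of $\mathcal C$ have type I. Its dimension shows that it is irreducible.
- In the representations built from $\tilde H$, let $e_c$ be the projection onto the fixed space of $u_{\tilde c}$. Then $p=0$. For $j=0$ we have $e_z=e_{z'}$, so $\mathcal W^+$ and $\mathcal W^-$ have type II with the same $r$.
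- For $j=1$ we have $e_ze_{z'}=0$, because $z$ and $z'$ bound a subsurface of Euler characteristic $-2$. So the constituents of $\mathcal W'$ have type III. Its dimension shows that it is irreducible.
- The constituents of $\mathcal F$ and $\mathcal F'$ have type IV, with $\mu$ the eigenvalue of the trivial colour. The spaces $\varepsilon\mathcal F$ and $\varepsilon\mathcal F'$ are those of genus one, namely $X$ and $\chi_\lambda$. By the proof of Proposition 2.4, $\mathcal F$ and $\mathcal F'$ are irreducible and inequivalent. ∎

Some condition on the genus is necessary, since in genus 2 the Jones representations form a continuous family [14].

## 3. The representations with at least three eigenvalues

We call an irreducible $\Sigma$-module *wide* if it has at least three eigenvalues. In this section we show that, after removing a handle, a wide module contains at least four wide modules. The multiplicity spaces are $B_3$-modules, so we must exclude those of total dimension at most 3.

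### 3.1 The boundary twists

**Lemma 3.1.** *Let $\Sigma$ have genus $h\ge3$, and let $W$ be an irreducible $\Sigma$-module which is not wide. There is a number $\theta$ such that:*

*(i) The twist along each admissible boundary component acts on $W$ by $1$ or $\theta$.*

*(ii) If $h\ge4$, the eigenvalues of $W$ lie in $\{1,\theta\}$.*

*(iii) If $W$ has two eigenvalues and $r\ne-1$, no nonzero vector is fixed by $t_1,\dots,t_4$.*

*Proof.* The case of one eigenvalue is Remark 1.3(iii). Suppose that there are two.

**C1.** *$r=-1$.* Every nonseparating twist has square $\lambda^2$. Let $c$ be an admissible boundary component or, if $h\ge4$, a nonseparating curve of $\Sigma$. We prove that $t_c^2=1$, which gives (i) and (ii) with $\theta=-1$.

Choose a nonseparating five-holed sphere in $\Sigma$ having $c$ as a boundary component. View it as a disc with holes $0,1,2,3$ in convex position, the hole $0$ being $c$. Let $s_I$ be the lifted twist along the convex curve around the holes in $I$. We have $s_I^2=\lambda^2$ for $I\ne\{0\}$.

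Let $I$ be $\{2\}$, $\{3\}$ or $\{2,3\}$. By the lantern relation, the product of $s_{01}$ and $s_{0I}$, in some order, equals $s_0s_1s_Is_{01I}s_{1I}^{-1}$. The five factors of this last expression commute. Squaring, we obtain
$$[s_{01},s_{0I}]=s_0^2.$$
A further lantern relation writes $s_{023}$ as a product of $s_{02}$, $s_{03}$ and elements commuting with $s_{01}$. As $s_0$ commutes with all these twists, we get $s_0^2=s_0^4$. Hence $s_0^2=1$.

For the other two cases, let $c$ be an admissible boundary component or a nonseparating curve of $\Sigma$. Choose a nonseparating four-holed sphere $L$ with boundary $a,a',c,d$. Choose a curve $b$ dual to $a$ and $a'$ which meets $L$ in one arc. By a change of coordinates, $(a,b,a')=(c_1,c_2,c_3)$, and $z$ is the curve of $L$ surrounding $a$, $a'$ and this arc. Let $x$ be a curve of $L$ which surrounds $a$ and $c$ and meets $z$ twice.

The mapping class $T_bT_aT_{a'}T_b$ acts on $L$ as a half twist exchanging $a$ and $a'$. It takes $x$ to a curve $y$ such that $x,y,z$ are the interior curves of a lantern.

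The space $K=e_1e_3W$ is nonzero, and it is preserved by the twists in $L$. It lies in the sector $(22)$, where
$$t_2t_1t_3t_2=(t_1t_2)^3t_1^{-2}.$$
This element therefore acts on $K$ by a scalar, and so $t_x=t_y$ on $K$. The lantern relation becomes
$$\mu^2t_ct_d=t_x^2t_z\qquad\text{on }K.\tag{5}$$
The pair of pants bounded by $a',x,d$ is nonseparating. So is the one bounded by $a,x,c$, when $c$ is nonseparating in $\Sigma$.

**C2.** *Types I, II and IV.* Here $e_1e_3=e_1e_z$. In words, if one boundary twist of a nonseparating pair of pants acts by $\mu$, the other two agree. On $K$ we thus have $t_z=\mu$ and $t_x=t_d$, and (5) reads $\mu t_c=t_d$.

When $c$ is nonseparating in $\Sigma$ we also have $t_c=t_x$, so $\mu=1$. When $c$ is a boundary component, it follows that $t_c=t_d$ on $K$, so $t_c$ acts by $1$ or $\lambda$. We take $\theta=\lambda$. Statement (iii) holds because $p=0$.

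**C3.** *Type III.* Here $e_1e_3e_z=0$, so the three boundary twists of a nonseparating pair of pants never all act by $\mu$. In particular $t_z=\lambda$ on $K$.

Let $c$ be nonseparating in $\Sigma$. The triple $(a,a',x)$ is then equivalent to $(c_1,c_3,c_5)$. By Proposition 2.5, $t_x=\mu$ on some nonzero vector of $K$. On this vector $t_c=t_d=\lambda$, and (5) gives $\lambda=1$. Hence $\mu^3=1$.

Now let $c$ be a boundary component. A joint eigenvalue of $(t_x,t_d)$ on $K$ is $(1,1)$, $(1,\mu)$ or $(\mu,1)$. By (5), $t_c$ acts by $\mu$, $1$ or $1$ respectively. We take $\theta=\mu$. Statement (iii) holds because $f_5=0$. ∎

**Lemma 3.2.** *Let $\Sigma$ have genus $h\ge5$ and let $W$ be wide. For every nonseparating pair of curves $a,a'$, the operators $t_a,t_{a'}$ have a joint eigenvalue $(\theta,\theta')$ on $W$ such that $1,\theta,\theta'$ are distinct.*

*Proof.* All such pairs are equivalent, so suppose that the statement fails for all of them. Choose an eigenvalue $\theta\ne\pm1$ of $W$, and let $W_a$ be the $\theta$-eigenspace of $t_a$.

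Then $W_a$ is a $(\Sigma\setminus a)$-module with eigenvalues in $\{1,\theta\}$. By Remark 1.3(iii), both eigenvalues occur in each of its irreducible constituents. Let $Y$ be a genus 2 subsurface with one boundary component, disjoint from $a$. By Lemma 3.1(iii), $\Gamma(Y)$ fixes no nonzero vector of $W_a$. By unitarity,
$$W_a\subset Z(Y):=\sum_{c}W_c,$$
where $c$ runs over the nonseparating curves of $Y$.

Let $Y$ and $Y'$ be neighbourhoods of $c_1\cup\dots\cup c_4$ and $c_7\cup\dots\cup c_{10}$. It follows that $Z(Y)=Z(Y')$. Every generator other than $c_5$ lies in $Y$ or is disjoint from $Y$, and $c_5$ is disjoint from $Y'$. So $Z(Y)$ is invariant, and $Z(Y)=W$.

However, $t_7$ has only the eigenvalues $1$ and $\theta$ on $Z(Y)$. This is a contradiction. ∎

### 3.2 The representations of $B_3$ of dimension at most 3

**Proposition 3.3.** *Let $\Sigma$ have genus at least 3 and let $U$ be an irreducible $\Sigma$-module. Let $B_3$ act on $U$ through the twists along two dual curves. If the dimensions of the pairwise nonisomorphic irreducible constituents of this action add up to at most 3, then $U$ is not wide.*

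*Proof.* The constituents are the same for all dual pairs. We distinguish three cases.

**C1.** *All constituents are characters.* Then Remark 1.3(ii) applies.

**C2.** *One constituent has dimension 2.* A third eigenvalue $\nu$ would have to come from a character. The $\nu$-eigenspaces of $t_a$ and $t_b$ would then coincide for all dual curves $a,b$. This eigenspace would be a proper nonzero invariant subspace, which is impossible.

**C3.** *$U$ is a multiple of one irreducible module $X_3$ of dimension 3.* We show that this case does not occur.

The central elements $(t_1t_2)^3$ and $(t_2t_3)^3$ act on $U$ by the same scalar $\gamma$. Thus $t_2t_1^2t_2=\gamma t_1^{-2}$, and
$$(t_1t_2t_3)^4=(t_1t_2)^3\,t_3(t_2t_1^2t_2)t_3=\gamma^2t_1^{-2}t_3^2.$$
By symmetry this also equals $\gamma^2t_3^{-2}t_1^2$. So $t_3^4=t_1^4$ commutes with $t_3$ and $t_4$. By Schur's lemma, the fourth powers of the twists are scalar.

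The quotient of $B_3$ by its centre and the fourth powers of its generators is the symmetric group $\mathfrak S_4$. Its Schur multiplier has order 2, so its projective representations of dimension 3 are linear. After rescaling all the twists by one scalar, the two generators of $B_3$ therefore act on $X_3$ as quarter turns about two perpendicular axes. Hence, for dual curves $a,b$:

- $t_a^2$ and $t_b^2$ are commuting involutions with no common nonzero fixed vector;
- $t^2_{T_a(b)}=t_a^2t_b^2$.

Let $v$ be a common eigenvector of $t_1^2,\dots,t_4^2$. Write $t_j^2v=\eta_{j-1}\eta_jv$, with signs $\eta_0,\dots,\eta_4$. For $0\le i<j\le4$, define
$$c_{i,i+1}=c_{i+1},\qquad c_{ij}=T_{c_j}(c_{i,j-1})\quad(j>i+1).$$
Then $c_{ij}$ and $c_{jk}$ are dual for $i<j<k$, and induction gives $t_{c_{ij}}^2v=\eta_i\eta_jv$.

Three of the five signs are equal, say $\eta_i=\eta_j=\eta_k$ with $i<j<k$. Then $v$ is fixed by $t_{c_{ij}}^2$ and $t_{c_{jk}}^2$, a contradiction. ∎

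### 3.3 The growth of the dimension

**Proposition 3.4.** *Let $\Sigma$ have genus $h\ge5$, let $E\subset\Sigma$ be a handle, and let $W$ be a wide $\Sigma$-module. As a $(\Sigma\setminus E)$-module, $W$ has at least four wide constituents, counted with multiplicity.*

*Proof.* The group $B_3$ of the handle commutes with $\Gamma(\Sigma\setminus E)$. So $W=\bigoplus_iX_i\otimes W_i$, where the $W_i$ are pairwise nonisomorphic irreducible $(\Sigma\setminus E)$-modules and the $X_i$ are $B_3$-modules. Suppose that
$$\sum_{W_i\text{ wide}}\dim X_i\le3.$$

Choose a nonseparating pair $a,a'$ in $\Sigma\setminus E$. Let $U\subset W$ be the joint eigenspace for the pair $(\theta,\theta')$ given by Lemma 3.2.

The surface $\Sigma\setminus E$ has genus at least 4. By Lemma 3.1(ii), every $W_i$ that has both $\theta$ and $\theta'$ as eigenvalues is wide. So $U$ lies in the sum of the $X_i\otimes W_i$ with $W_i$ wide.

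Now $U$ is a module for $\Sigma'=\Sigma\setminus(a\cup a')$, which has genus at least 3 and contains $E$. By Proposition 3.3, an irreducible $\Sigma'$-submodule of $U$ is not wide. But the admissible boundary twists $t_a$ and $t_{a'}$ act on it by $\theta$ and $\theta'$. This contradicts Lemma 3.1(i). ∎

**Theorem 3.5.** *If $\Sigma$ has genus $h\ge4$, every wide $\Sigma$-module has dimension at least $13\cdot4^{h-4}$.*

*Proof.* By Proposition 3.4 and induction, it is enough to treat $h=4$.

Let $a$ be a nonseparating curve, and consider an eigenspace of $t_a$ for an eigenvalue other than $1$. It is a module for the genus 3 surface $\Sigma\setminus a$. By Remark 1.3(ii) and (iii), twists along dual curves do not commute on it.

A chain of seven curves in $\Sigma\setminus a$ makes this eigenspace a nonabelian unitary representation of $B_8$. By E. Formanek [5], an irreducible representation of $B_n$ has dimension 1 or at least $n-2$. So the eigenspace has dimension at least 6.

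There are at least three eigenspaces, and at least two of them are of this kind. The total dimension is therefore at least $6+6+1$. ∎

## 4. An application: The representations of dimension less than $13\cdot4^{g-4}$

We now combine the two previous sections and determine $N_g$.

**Theorem 4.1.** *Let $g\ge4$. Up to complex conjugation, every nontrivial irreducible projective unitary representation of $\mathrm{Mod}(S)$ of dimension less than $13\cdot4^{g-4}$ appears in the following table.*

| Representation | Dimension | Factors through $\mathrm{Mod}(S_g)$ |
|---|---|---|
| $\mathcal C$ | $2^g$ | yes |
| $\mathcal W^\pm$ | $(3^g\pm1)/2$ | yes |
| $\mathcal W'$ | $3^g$ | if and only if $g\equiv1\pmod3$ |
| $\mathcal F$ | $F_g$ | yes |
| $\mathcal F'$ | $F_{g+1}-2F_g$ | no |

*Proof.* By Theorem 3.5, a twist has at most two eigenvalues. By V. Landazuri and G. Seitz [18], a nontrivial complex projective representation of $Sp_{2g}(\mathbb F_2)$, $g\ge4$, has dimension at least
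$$2^{g-2}(2^{g-1}-1)>13\cdot4^{g-4}.$$
The list now follows from Theorem 2.6.

For the last column, only $\mathcal W'$ and $\mathcal F'$ need an argument. Let $d,d'$ be nonseparating curves that bound a pair of pants together with $\partial S$. The kernel of $\mathrm{Mod}(S)\to\mathrm{Mod}(S_g)$ is normally generated by $T_dT_{d'}^{-1}$, by the Birman exact sequence and the lantern relation. Since $r^2\ne1$, this element acts by a scalar exactly when $e_d=e_{d'}$.

The curves $d,d'$ also bound a subsurface of Euler characteristic $2-2g$. So in $\mathcal W'$ the equality holds exactly when 3 divides $2-2g$. In $\mathcal F'$ it fails, because there is a basis vector in which $d$ and $d'$ have different colours. ∎

**Remark 4.2.** The group $Sp_{2g}(\mathbb F_2)$ has an irreducible representation of dimension $(2^g-1)(2^{g-1}-1)/3<4^g/6$ (see [21]), which is not in the table. Hence the range in Theorem 4.1 cannot be enlarged by a factor of $3.3$.

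**Corollary 4.3.** *Let $g\ge17$ and $N\le F_g$. A homomorphism $\mathrm{Mod}(S_g)\to PU(N)$ has infinite image if and only if $N=F_g$ and it is equivalent to $\mathcal F$ or to its complex conjugate. In particular, $N_g=F_g-1$.*

*Proof.* We have
$$F_{17}=862\,109\,375<872\,415\,232=13\cdot4^{13},$$
and $F_{g+1}<4F_g$. So Theorem 4.1 applies to every irreducible constituent. If one constituent is $\mathcal F$ or its conjugate, it is the whole representation, and the image is infinite.

Otherwise every constituent has finite projective image. In the image $G\subset PU(N)$, the elements that act by a scalar on each constituent then form a central subgroup of finite index. By Schur's theorem, $[G,G]$ is finite. Since $G$ is perfect, it is finite. ∎

**Corollary 4.4.** *The following hold for $\mathrm{Mod}(S)$ and for $\mathrm{Mod}(S_g)$.*

*(i) For $g\ge4$, every linear unitary representation of dimension less than $13\cdot4^{g-4}$ has finite image.*

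*(ii) For $g\ge8$, the smallest dimension of a nontrivial linear unitary representation is $(3^g-1)/2$. It is attained only by $\mathcal W^-$ and its complex conjugate.*

*Proof.* For a linear representation we may take $t_c=\rho(T_c)$, so that $\zeta=1$ in (1).

In types I and IV we have $\mu=1$, by the proof of Lemma 3.1, and $n_{22}=2$. Evaluating (1) on the sector $(22)$ gives $\zeta=\lambda^6\ne1$. So these types do not occur in a linear representation.

By Theorem 4.1, the nontrivial constituents in this range are therefore projectively equivalent to $\mathcal W^\pm$, $\mathcal W'$ or their conjugates. Statement (i) follows from Schur's theorem, as above.

For (ii), we have $(3^g-1)/2<13\cdot4^{g-4}$ when $g\ge8$. The representation $\mathcal W^-$ is linear, and a projective representation of a perfect group has at most one linear lift. ∎
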